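# Estimating the Longest Increasing Subsequence with $O(\log n)$ Queries

Claude

*Autonomous unpublished manuscript*

### (Gridding, Sparingly)

**Abstract.** An *increasing subsequence* of an array $f\colon[n]\to\mathbb R$ is a set of positions on which $f$ is monotone. Estimating the length of the longest one within $\pm\varepsilon n$ is the same problem as estimating the Hamming distance from $f$ to monotonicity. The algorithm of Saks and Seshadhri (FOCS 2010) does this with $(1/\varepsilon)^{O(1/\varepsilon)}(\log n)^{O(1)}$ queries, while the known lower bound for adaptive algorithms is $\Omega(\log n)$. We prove the following.

1. For every fixed $\varepsilon$, $O(\log n)$ queries suffice. This settles the dependence on $n$: on the line, tolerant monotonicity testing costs only a constant factor more than ordinary testing.
2. The dependence on $1/\varepsilon$ need not be exponential. Our algorithm uses $2^{O(\log^3(1/\varepsilon))}\log n$ queries and time.
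3. The same bound holds for arrays with values in any partially ordered set.

The proof uses a recursive gridding, loosely related to the gridding technique of Canonne, Grigorescu, Guo, Kumar and Wimmer, and treats the choice of where to grid as an optimal stopping problem.

## 1 Introduction

A set of indices $i_1<\dots<i_r$ is an *increasing subsequence* of $f\colon[n]\to\mathbb R$ if $f(i_1)\le\dots\le f(i_r)$. We write $\mathrm{lis}(f)$ for the largest such $r$. The least number of values one must change to make $f$ monotone is $n-\mathrm{lis}(f)$.

Deciding whether this number is zero or at least $\varepsilon n$ takes $\Theta(\log n)$ queries for small constant $\varepsilon$ [EKKRV00, Fis04]. Estimating it has proved much harder. The first sublinear algorithms lost a factor of about two [PRR06, ACCL07]. Saks and Seshadhri [SS17] then achieved additive error $\varepsilon n$ with $(1/\varepsilon)^{O(1/\varepsilon)}(\log n)^c$ queries, for an absolute constant $c$. To our knowledge this is still the best bound for general arrays.

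It leaves two questions open. First, does estimation require more than $\log n$ queries? It does for non-adaptive algorithms [NV21], and Newman and Varma [NV24] raise the prospect of an adaptive lower bound. Second, is the exponential dependence on $1/\varepsilon$ necessary? Because of it, the bound is no better than reading the whole array already at $\varepsilon=1/\log n$. We answer both questions in the negative.

### 1.1 Our results

#### 1.1.1 Real-valued arrays

**Theorem 1.1.** *There is an adaptive algorithm that, given $\varepsilon\in(0,1/2]$ and query access to $f\colon[n]\to\mathbb R$, outputs a number within $\varepsilon n$ of $\mathrm{lis}(f)$ with probability at least $3/4$. Its query complexity and running time are $2^{O(\log^3(1/\varepsilon))}\log n$.*

| Error parameter | [SS17] | Theorem 1.1 |
|---|---|---|
| constant | $(\log n)^c$ | $O(\log n)$, which is optimal |
| $1/\mathrm{polylog}\,n$ | not sublinear once $\varepsilon\le 1/\log n$ | $2^{O((\log\log n)^3)}$ |
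| $2^{-o(\log^{1/3}n)}$ | not sublinear in general | $n^{o(1)}$ |

*Table 1: Queries for estimating $\mathrm{lis}(f)$ within $\pm\varepsilon n$.*

In particular, a $(1+o(1))$-approximation of $\mathrm{lis}(f)$ can be computed in time $n^{o(1)}$ whenever $\mathrm{lis}(f)\ge n/2^{o(\log^{1/3}n)}$. We also determine the complexity of tolerant testing.

**Corollary 1.2.** *There is a constant $\varepsilon_0>0$ such that, for all fixed $0\le\varepsilon_1<\varepsilon_2\le\varepsilon_0$, distinguishing arrays $\varepsilon_1$-close to monotone from arrays $\varepsilon_2$-far from monotone has query complexity $\Theta(\log n)$.*

#### 1.1.2 Partial orders and piecewise monotone arrays

The algorithm uses no property of the values except transitivity. What we actually prove is the following.

**Theorem 1.3.** *Let $\prec$ be a strict partial order on $[n]$ such that $p\prec q$ implies $p<q$. The size of its longest chain can be estimated within $\varepsilon n$, with probability at least $3/4$, using $2^{O(\log^3(1/\varepsilon))}\log n$ time and queries of the form "is $p\prec q$?".*

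Theorem 1.1 is the case where $p\prec q$ means $p<q$ and $f(p)\le f(q)$. Other choices cover strictly increasing subsequences and arrays of vectors in any dimension.

Call $f$ *$k$-piecewise monotone* if $[n]$ splits into at most $k$ intervals, on each of which $f$ is non-decreasing or non-increasing.

**Corollary 1.4.** *The distance from $f\colon[n]\to\mathbb R$ to being $k$-piecewise monotone can be estimated within $\varepsilon$ using $\tilde O(k^2)\cdot 2^{O(\log^3(1/\varepsilon))}\log n$ queries.*

### 1.2 Proofs overview and technical contribution

**Gridding.** A related form of gridding appears in the tolerant tester for Boolean $k$-monotone functions of Canonne et al. [CGGKW16]. It cuts the domain into a number of blocks independent of $n$, shows that an optimal solution nearly respects the blocks, and optimizes over all block structures using sampled estimates. For a Boolean range, one gridding is enough, because the optimal solution is constant on most blocks.

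For a real range, an increasing subsequence passes through a chain of blocks, and each of them is a new instance of the problem. We must therefore recurse. Optimizing over a grid at each of the $\log n$ scales is too expensive.

**Gridding is rarely needed.** By default we cut a block at a random point, with no optimization. We define a game in which a player may replace this default by a chain of blocks from a sampled grid. Our main structural result is that $O(\log^2(1/\varepsilon))$ griddings per branch suffice for a nearly optimal score, however large $n$ is. The reason is that a point which makes a bad cut is itself eliminated within $O(\log(1/\varepsilon))$ scales, on average. As in the line tester of [CGGKW16], we then cap the work spent on any branch and show that the caps change the answer very little.

**Deciding where to grid.** The good strategy knows the longest chain, and the algorithm does not. So we estimate the value of the game instead. Along a random branch this is an optimal stopping problem, in which stopping means gridding. Backward induction would nest one layer of sampling per opportunity to grid, which is again exponential in $1/\varepsilon$. We use the dual formulation of optimal stopping and prove that iterating it reduces the error by a factor $3/4$ per step, regardless of the horizon. The nesting depth drops to $O(\log^2(1/\varepsilon))$, and each layer costs a factor $\mathrm{poly}(1/\varepsilon)$.

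### 1.3 Discussion and open problems

Our dependence on $n$ is optimal. We do not determine the dependence on $\varepsilon$, and in particular we do not obtain a polynomial bound.

> *Can $\mathrm{lis}(f)$ be estimated within $\pm\varepsilon n$ with $\mathrm{poly}(1/\varepsilon)\log n$ queries?*

With our method this would require both nesting depth $O(\log(1/\varepsilon))$ and constant overhead per layer. The second obstacle already arises for a single stopping time.

> *Given a simulator for a process with horizon $D$, can its optimal stopping value be estimated within $\varepsilon$ in time $\mathrm{poly}(D/\varepsilon)$?*

Theorem 4.1 gives $D^{O(\log(1/\varepsilon))}$.

### 1.4 Related work

The closest earlier work is [SS17]. The recursive decomposition of an array into boxes, cut either at a single point or along a chain in a sampled grid, is due to them. Our bound on the number of griddings and our way of evaluating the recursion are different. The gridding of [CGGKW16] extends work of Fattal and Ron [FR10]. Charging against a random pivot is in the spirit of [ACN08].

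When $\mathrm{lis}(f)=\lambda n$ with $\lambda$ small, a line of work [RSSS19, MS21, NV21, ANSS22] gives fast algorithms whose approximation factor grows with $1/\lambda$. The last of these obtains a factor $\lambda^{-o(1)}$ in time $n^{o(1)}/\lambda$. Those results apply to smaller $\lambda$ than ours, but they do not give factors close to one. Non-adaptive algorithms with error $\varepsilon n$ need $(\log n)^{\Omega(\log(1/\varepsilon))}$ queries [NV21], so adaptivity is essential in Theorem 1.1.

The dual formulation of optimal stopping is due to Rogers [Rog02] and to Haugh and Kogan [HK04]. Chen and Glasserman [CGl07] studied its iteration, which becomes exact after as many steps as the horizon. Chen and Goldberg [CGo18] gave a related expansion with error $O(1/k)$ at nesting depth $k$. We have not seen the geometric rate of Lemma 4.2 stated before. Lemma 4.4 is standard multilevel Monte Carlo [Hei01, Gil08]; see [SW23] for nested expectations.

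### 1.5 Organization of the paper

Section 2 fixes notation. Section 3 defines the game and bounds its value, and Section 4 treats optimal stopping. These two sections can be read independently. Section 5 combines them to prove Theorem 1.3, and Section 6 proves the corollaries.

## 2 Preliminaries

Logarithms are binary, except for $\ln$, and $n\ge2$. Arithmetic operations and drawing a uniform integer from an interval have unit cost.

Fix an order $\prec$ as in Theorem 1.3, and let $\mathrm{ht}$ be the size of its longest chain. Add $0$ as a least element and $n+1$ as a greatest element. Two distinct points *conflict* if they are incomparable.

**Blocks.** For $a\prec b$, the *block* $B=(a,b)$ consists of the points $z$ with $a\prec z\prec b$, and $|B|$ is their number. Its *interval* is $\{a+1,\dots,b-1\}$, and its *width* is $w(B)=b-a-1$. The *root* is the block $(0,n+1)$.

Let $C=\{c_1\prec\dots\prec c_r\}$ be a nonempty chain in $B$. *Cutting along $C$* has three effects:

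- it *collects* the points of $C$;
- it produces the *parts* $(a,c_1),(c_1,c_2),\dots,(c_r,b)$;
- it *drops* the points of $B$ that conflict with some point of $C$.

The following is immediate from transitivity.

**Fact 2.1.** *Every point of $B$ is collected, is dropped, or lies in one part, and these cases are exclusive. Points in different parts are comparable. Moreover, $w(B)=|C|+\sum_{B'}w(B')$, where $B'$ ranges over the parts.*

## 3 On gridding

### 3.1 The game

Fix $\eta\in(0,1/16]$. Let $K$ be the least positive integer for which $L_0:=14(\ln(K+1)+2)$ is at most $\eta K$, and set
$$L=\lceil 2L_0\rceil\lceil\log(1/\eta)\rceil,\qquad H=\Big\lceil\frac{K+L_0}{\eta}\Big\rceil,\qquad Q=\Big\lceil\frac{17(K+1)\log n}{\eta}\Big\rceil .$$
Then $K,H\le\mathrm{poly}(1/\eta)$ and $L=O(\log^2(1/\eta))$.

A *round* in a block $B$ of positive width proceeds as follows.

1. Draw uniform indices from the interval of $B$ until $K+1$ draws have landed in $B$. The first of these is the *pivot* $p$. The other $K$ are the *test points*, and they form the set $T$.
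2. The round is *contested* if some test point conflicts with $p$. If it is not contested, cut along $\{p\}$.
3. If it is contested, the player either cuts along $\{p\}$, or *grids* $B$ by cutting along a nonempty chain of their choice contained in $T$.

The game starts at the root and continues independently in each part of positive width. Three *caps* apply along every branch:

- the parts produced by the $L$-th gridding are discarded;
- a block is discarded if its round is the $(H+1)$-th contested one;
- a block is discarded if its round would bring the total number of draws above $Q$.

The *score* is the number of collected points. Let $\mathrm{val}$ be the largest expected score of any strategy for the fixed order $\prec$.

**Proposition 3.1.** $\ \mathrm{ht}-4\eta n\le\mathrm{val}\le\mathrm{ht}$.

The collected points always form a chain, which gives the upper bound. For the lower bound, fix a longest chain $S$ and use the following strategy.

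> Let $Z$ be the set of points of $B$ that conflict with some point of $T\cap S$. If $p\in Z$, grid along $T\cap S$. Otherwise cut along $\{p\}$.

This is legal, because $p\in Z$ implies that the round is contested. The *free play* is the play of this strategy with no caps, in which rounds are played in nonempty blocks only. Let $X_B$ be the number of draws in the round at $B$. The proposition follows from two claims.

**Claim 3.2.** *In the free play started at any block $B_0$,*
$$\mathbb E\sum_{B\text{ gridded}}|B|\le L_0|B_0| .$$

**Claim 3.3.** *In the free play started at the root:*

1. *the expected number of dropped points of $S$ is at most $L_0n/K$;*
2. $\mathbb E\sum_{B\text{ contested}}|B|\le(K+L_0)n$;
3. $\mathbb E\sum_B|B|X_B\le 17(K+1)\,n\log n$.

*Proof of Proposition 3.1.* View the capped play as a truncation of the free play. Each point of $S$ is collected in the capped play, unless it is dropped in the free play or lies in a discarded block. By Claim 3.3(1), the expected number dropped is at most $\eta n$. It remains to show that each cap discards at most $\eta n$ points in expectation.

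A point discarded by the second cap lies in more than $H$ contested blocks. A point $z$ discarded by the third cap has $\sum_{B\ni z}X_B>Q$. Markov's inequality and parts 2 and 3 of Claim 3.3 give the bound for these two caps.

For the first cap, let $M_j(B_0)$ be the expected total size of the blocks where the $j$-th gridding on a branch occurs, in the free play from $B_0$. This is non-increasing in $j$, and its sum over $j\ge1$ is at most $L_0|B_0|$ by Claim 3.2. Hence $M_J(B_0)\le|B_0|/2$ for $J=\lceil2L_0\rceil$. Applying this to the parts produced by the $(iJ)$-th griddings gives $M_{(i+1)J}\le M_{iJ}/2$. Therefore $M_L(\text{root})\le\eta n$. ∎

### 3.2 Counting the griddings

Consider one round of the free play, in a block $B$ with $N=|B|\ge1$. The pivot and the test points are independent and uniform in $B$. For $z\in B$, let $\Gamma_B(z)$ be the set of points of $S\cap B$ that conflict with $z$, and put $x_z=|\Gamma_B(z)|/N$. Then $z\in Z$ exactly when $T$ meets $\Gamma_B(z)$.

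Let $\beta=\Pr[p\in Z]$ be the probability of gridding, and let $\kappa_z=\Pr[p\in Z\text{ and }z\in Z]$. Since $p$ is independent of $Z$,
$$\beta N=\mathbb E|Z|=\sum_{z\in B}\big(1-(1-x_z)^K\big)\le\sum_{z\in B}\min(Kx_z,1),\tag{1}$$
$$\sum_{z\in B}\kappa_z=\frac{\mathbb E|Z|^2}{N}\ge\beta^2N.\tag{2}$$

Call $p$ *central* if at most $3N/4$ points of $B$ have a smaller index and at most $3N/4$ have a larger one. At least half the points of $B$ are central. So the probability $\alpha$ that $p$ is central and $p\notin Z$ satisfies
$$\alpha\ge\tfrac12-\beta.\tag{3}$$

*Proof of Claim 3.2.* Define the potential
$$\phi_B(z)=\ln(K+1)+2-\ln\Big(1+K\frac{|\Gamma_B(z)|}{|B|}\Big),\qquad \Phi(B)=\sum_{z\in B}\phi_B(z).$$
Note that $2\le\phi_B(z)\le L_0/14$. We show that
$$\Phi(B)-\mathbb E\sum_{B'}\Phi(B')\ge\frac{\beta N}{14},\tag{4}$$
where $B'$ ranges over the parts. By induction on $|B|$, the expected total size of the gridded blocks is then at most $14\Phi(B_0)\le L_0|B_0|$.

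Fix $z\in B$ and write $u=Kx_z$. Let $\Delta_z=\phi_B(z)-\phi_{B'}(z)$ if $z$ ends up in a part $B'$. If $z$ is collected or dropped, let $\Delta_z=\phi_B(z)$, which is at least $2$.

*Case 1: the block is gridded.* If $z\in Z$, then $z$ is dropped and $\Delta_z\ge2$. Suppose instead that $z$ lies in a part $B'$. No point of $\Gamma_B(z)$ is collected, since $z\notin Z$. None is dropped, since $S$ is a chain. By Fact 2.1 they all lie in $B'$. Thus $\Gamma_{B'}(z)=\Gamma_B(z)$ and $|B'|\le N$, so $\Delta_z\ge0$.

*Case 2: the block is cut at $p$.* Put $v=K|\Gamma_B(z)\cap\Gamma_B(p)|/N$. Let $\lambda=4/3$ if $p$ is central, and $\lambda=1$ otherwise. If $z$ lies in a part $B'$, then Fact 2.1 gives $\Gamma_{B'}(z)=\Gamma_B(z)\setminus\Gamma_B(p)$, and $|B'|\le N/\lambda$. Since $t\mapsto\ln(1+t)$ is $1$-Lipschitz on $[0,\infty)$,
$$\Delta_z\ge\ln\frac{1+\lambda(u-v)}{1+u}\ge\ln\frac{1+\lambda u}{1+u}-\frac43v .$$
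We also have $\ln\frac{1+4u/3}{1+u}\ge\frac{u}{3+4u}\ge\frac17\min(u,1)$. Hence
$$\Delta_z\ge\tfrac17\min(u,1)\cdot\mathbf 1[p\text{ central}]-\tfrac43v .$$
This also holds if $z$ lies in no part, since then $\Delta_z\ge2$.

The negative term is paid for by Case 1. Conditioned on $p$,
$$\mathbb E\big[v\cdot\mathbf 1[p\notin Z]\,\big|\,p\big]=K\,\frac{|\Gamma_B(z)\cap\Gamma_B(p)|}{N}\,(1-x_p)^K .$$
The right side is at most the probability that exactly one of the $K$ test draws lands in $\Gamma_B(p)$ and that this draw also lies in $\Gamma_B(z)$. On that event both $p$ and $z$ are in $Z$. Therefore $\mathbb E[v\cdot\mathbf 1[p\notin Z]]\le\kappa_z$.

Combining the two cases,
$$\mathbb E\Delta_z\ge\Big(2-\frac43\Big)\kappa_z+\frac\alpha7\min(Kx_z,1).$$
Summing over $z$ and using (1), (2) and (3) gives
$$\sum_z\mathbb E\Delta_z\ge\frac23\beta^2N+\frac{\alpha\beta N}{7}\ge\Big(\frac23\beta^2+\frac{\beta}{14}-\frac{\beta^2}{7}\Big)N\ge\frac{\beta N}{14},$$
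which is (4). ∎

### 3.3 The remaining estimates

*Proof of Claim 3.3.* **Part 1.** Gridding drops no point of $S$, and a cut at $p$ drops $Nx_p$ of them. We have $Kx(1-x)^K\le1-(1-x)^K$ for $x\in[0,1]$. So by (1), the expected loss in one round is
$$\sum_{p\in B}x_p(1-x_p)^K\le\frac{\beta N}{K}.$$
Sum over all rounds and apply Claim 3.2.

**Part 2.** Let $y_p\ge x_p$ be the fraction of $B$ that conflicts with $p$. Given $p$, the probability that the round is contested but not gridded is
$$(1-x_p)^K-(1-y_p)^K\le K(y_p-x_p)(1-x_p)^{K-1}\le Ky_p(1-x_p)^K .$$
Multiplied by $N$, the last expression is $K$ times the expected number of points dropped by a cut at $p$ in this round. Each point is dropped at most once. So these rounds contribute at most $Kn$, and the gridded rounds contribute at most $L_0n$.

**Part 3.** A gridding drops $Z$, and a cut at a central pivot leaves parts of size at most $3N/4$. By (2) and (3), the largest part has expected size at most
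$$N\Big(1-\beta^2-\frac\alpha4\Big)\le N\Big(\frac78+\frac\beta4-\beta^2\Big)\le\frac{57}{64}N .$$
Hence a fixed index lies in the interval of a nonempty block at depth $t$ with probability at most $\min(1,n(57/64)^t)$. The sum of this over $t\ge0$ is at most $17\log n$. It follows that $\mathbb E\sum_Bw(B)\le17n\log n$, the sum being over nonempty blocks. Finally, $\mathbb E[X_B\mid B]=(K+1)w(B)/|B|$. ∎

## 4 On optimal stopping

Consider a Markov chain on a finite set $\Omega$, some of whose states are *terminal*. Assume that every trajectory $s_0,s_1,\dots,s_\tau$ ends at a terminal state after $\tau\le D$ steps. For non-terminal $s$, write $PU(s)=\mathbb E[U(s_1)\mid s_0=s]$. The norm $\|\cdot\|$ is the supremum norm.

The *Snell envelope* $\mathsf Sr$ of a reward $r\colon\Omega\to[0,1]$ equals $r$ at terminal states and $\max(r,P\mathsf Sr)$ elsewhere. By backward induction, $\mathsf S$ is monotone and $\|\mathsf Sr-\mathsf Sr'\|\le\|r-r'\|$.

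A *reward rule of arity $m$* is a monotone map $R\colon[0,1]^\Omega\to[0,1]^\Omega$ with three properties:

- $\|R(U)-R(U')\|\le\|U-U'\|$;
- $R(U)(s)$ depends only on the values of $U$ at a list of at most $m$ states determined by $s$;
- if $s$ is terminal, $R(U)(s)$ does not depend on $U$.

Define $V_0=0$ and $V_j=\mathsf S(R(V_{j-1}))$ for $j\ge1$.

**Theorem 4.1.** *Let $D,m\ge2$ and $L\ge1$. Suppose that it costs at most $W$ to sample a transition, to produce the list for a state, or to evaluate $R$ at a state from the listed values. Then for any $s$ and any $\eta\in(0,1/2]$, one can estimate $V_L(s)$ within $3\eta$, with probability at least $3/4$, at cost $W\cdot(Dm)^{O(L+\log(1/\eta))}$.*

### 4.1 A contraction

Call $U\colon\Omega\to[0,1]$ a *majorant* of $r$ if $U=r$ at terminal states and $U\ge\max(r,PU)$ elsewhere. Every majorant is at least $\mathsf Sr$. Define
$$\mathsf D(U,r)(s)=\mathbb E\Big[\max_{0\le t\le\tau}\Big(r(s_t)+\sum_{i<t}\big(PU(s_i)-U(s_{i+1})\big)\Big)\ \Big|\ s_0=s\Big].\tag{5}$$

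**Lemma 4.2.** *If $U$ is a majorant of $r$, then $U'=\mathsf D(U,r)$ is also a majorant of $r$. Moreover $U'\le U$, and $\|U'-\mathsf Sr\|\le\frac34\|U-\mathsf Sr\|$.*

*Proof.* Put $a=U-PU\ge0$ at non-terminal states and $b=U-r\ge0$. Along a trajectory, let
$$A_t=\sum_{i<t}a(s_i),\qquad \mu=\min_{0\le t\le\tau}\big(A_t+b(s_t)\big)\ge0 .$$
By telescoping, the maximum in (5) equals $U(s_0)-\mu$. Thus $U'=U-G$, where $G(s)=\mathbb E[\mu\mid s_0=s]\ge0$.

Taking $t=0$ in the minimum gives $G\le b$. At non-terminal states, restricting the minimum to $t\ge1$ gives $G\le a+PG$. These two inequalities say that $U'\ge r$ and $U'\ge PU'$. At terminal states $G=0$. So $U'$ is a majorant.

Now let $F=U-\mathsf Sr$ and $e=\|F\|$. We have $F=\min(b,\,a+PF)$ at non-terminal states, and $F=b=0$ at terminal ones. In particular, $A_t+F(s_t)$ is a submartingale.

Fix a starting state $s$ with $F(s)>0$, and put $\theta=F(s)/2$. Let $\sigma$ be the first time $t$ at which
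$$A_t+b(s_t)\le\theta,\qquad\text{or}\qquad s_t\text{ is non-terminal and }A_t+a(s_t)>\theta .$$
Up to and including this time we have $A_t\le\theta$. Since $b$ vanishes at terminal states, $\sigma$ is a stopping time with $\sigma\le\tau$.

If the first condition holds at $\sigma$, then $A_\sigma+F(s_\sigma)\le\theta$. Otherwise $A_\sigma+F(s_\sigma)\le\theta+e$. In the latter case $\mu>\theta$, because the first condition fails for all $t\le\sigma$, and $A_t>\theta$ for all $t>\sigma$. Optional stopping and Markov's inequality give
$$F(s)\le\mathbb E\big[A_\sigma+F(s_\sigma)\big]\le\theta+e\Pr[\mu>\theta]\le\theta+\frac{e\,G(s)}{\theta}.$$
Hence $G(s)\ge F(s)^2/(4e)$. Since $F(s)\le e$,
$$U'(s)-\mathsf Sr(s)\le F(s)-\frac{F(s)^2}{4e}\le\frac34e .$$
At states with $F(s)=0$, the bound follows from $\mathsf Sr\le U'\le U$. ∎

We run this iteration for all $j$ at once. Let $U_0^k=0$ for every $k$. For $j\ge1$, let $U_j^0$ equal $1$ at non-terminal states and the fixed reward at terminal states, and set
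$$U_j^{k+1}=\mathsf D\big(U_j^k,\ R(U_{j-1}^k)\big).$$

**Lemma 4.3.** *For all $j,k\ge0$ we have $0\le U_j^k-V_j\le8^j(7/8)^k$.*

*Proof.* Write $r_j^k=R(U_{j-1}^k)$ for $j\ge1$. We first show by induction on $k$ that $U_j^k$ is a majorant of $r_j^k$ and that $U_j^k\ge V_j$. This is clear for $k=0$.

Suppose it holds for $k$. By Lemma 4.2, $U_j^{k+1}$ is a majorant of $r_j^k$, and $U_j^{k+1}\le U_j^k$. The second fact, used for $j-1$, gives $r_j^{k+1}\le r_j^k$, with equality at terminal states. So $U_j^{k+1}$ is a majorant of $r_j^{k+1}$. Also $U_j^{k+1}\ge\mathsf Sr_j^k\ge V_j$, by monotonicity of $R$ and $\mathsf S$.

Let $e_j^k=\|U_j^k-V_j\|$. We have $V_j\le\mathsf Sr_j^k\le U_j^k$ and $\|\mathsf Sr_j^k-V_j\|\le e_{j-1}^k$. Lemma 4.2 therefore gives
$$e_j^{k+1}\le\tfrac34e_j^k+e_{j-1}^k .$$
Since $e_0^k=0$, $e_j^0\le1$ and $\frac34+\frac18=\frac78$, the bound follows by induction on $k$. ∎

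### 4.2 Evaluating nested expectations

Fix $M,W'\ge1$. A number in $[0,1]$ is *$0$-nested* if it can be computed at cost $W'$. It is *$(d+1)$-nested* if it is $d$-nested, or if it equals $\mathbb E[\Lambda(y_1,\dots,y_M)]$ for a random tuple $(\Lambda,y_1,\dots,y_M)$ such that:

- each $y_i$ is $d$-nested;
- $\Lambda\colon[0,1]^M\to\mathbb R$ is $1$-Lipschitz in each argument, and $\Lambda(y_1,\dots,y_M)\in[0,1]$;
- at cost $W'$ one can sample $\Lambda$ together with descriptions of the $y_i$, and evaluate $\Lambda$ at two given points.

**Lemma 4.4.** *For any $\xi\in(0,1]$, a $d$-nested number can be estimated with root mean square error at most $\xi$, at cost $W'(10^4M^5)^d\xi^{-4}$.*

*Proof.* We use induction on $d$, the case $d=0$ being clear. Put $c_d=W'(10^4M^5)^d$.

Given a sample of the tuple, let $Y=\Lambda(y_1,\dots,y_M)$ and $Y_0=0$. For $\ell\ge1$, obtain $Y_\ell$ by replacing each $y_i$ with a recursive estimate of error $2^{-\ell}/M$, clipped to $[0,1]$. Minkowski's inequality gives $\|Y_\ell-Y\|_{L^2}\le2^{-\ell}$ for all $\ell\ge0$. Hence $\|Y_\ell-Y_{\ell-1}\|_{L^2}\le3\cdot2^{-\ell}$ when both are computed from the same tuple.

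Let $g$ be the least integer with $2^{-g}\le\xi/2$. For each $\ell=1,\dots,g$, independently, average $6\cdot8^{g-\ell}$ independent copies of $Y_\ell-Y_{\ell-1}$. Output the sum of these averages.

The output has mean $\mathbb EY_g$, so its bias is at most $2^{-g}$. Its variance is at most
$$\sum_{\ell=1}^g\frac{9\cdot4^{-\ell}}{6\cdot8^{g-\ell}}\le3\cdot4^{-g}.$$
The mean square error is therefore at most $4\cdot4^{-g}\le\xi^2$. Since $2^g<4/\xi$, the cost is at most
$$\sum_{\ell=1}^g6\cdot8^{g-\ell}\big(W'+2Mc_d(M2^\ell)^4\big)\le36M^5c_d\,16^g\le c_{d+1}\,\xi^{-4}.\qquad∎$$

*Proof of Theorem 4.1.* Take $k=6\lceil3L+\log(1/\eta)\rceil$. Since $(7/8)^6<1/2$, Lemma 4.3 gives $\|U_L^k-V_L\|\le\eta$.

Set $M=(D+1)(m+2)$ and $W'=O(MW)$. We claim that every value of $U_j^i$ is $2i$-nested. This holds for $i=0$. If it holds for $i$, then every value of $PU_j^i$ is $(2i+1)$-nested.

Now consider the maximum in (5) that defines $U_j^{i+1}$. For a sampled trajectory, it is a function of at most $M$ values of $U_j^i$, $PU_j^i$ and $U_{j-1}^i$, counted with multiplicity. It is $1$-Lipschitz in each of them. Its true value is $U_j^i(s_0)-\mu$, which lies in $[0,1]$. This proves the claim for $i+1$.

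Apply Lemma 4.4 to $U_L^k(s)$ with $d=2k$ and $\xi=\eta$. By Markov's inequality for the squared error, the estimate is within $2\eta$ of $U_L^k(s)$ with probability at least $3/4$. ∎

## 5 On the line: proof of Theorem 1.3

Set $\eta=\varepsilon/8$, and take $K,L,H,Q$ from Section 3.1. We describe the game as a Markov chain that follows one random index.

**States.** An *open* state $(B,h,q)$ is a block of positive width, with $h$ contested rounds and $q$ draws remaining. A *contested* state $(B,h,q,p,T)$ is a block whose round has just been drawn and is contested, with the counters already updated. There are two terminal states, $\top$ and $\bot$.

**Transitions.** To *follow a cut at $p$* in $B$, choose a uniform index $i$ in the interval of $B$. If $i=p$, move to $\top$. Otherwise move to the open state of the part whose interval contains $i$.

- From a contested state, follow the cut at its pivot.
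- From an open state, draw a round. If the cap on draws or on contested rounds is exceeded, move to $\bot$. If the round is contested, move to the resulting contested state. Otherwise follow the cut at the pivot, and repeat unless $\top$ was reached. The whole sequence counts as one transition.

Every trajectory ends within $D=2H+2$ transitions. A transition costs $O(Q)$ time and comparisons.

**Rewards.** Let $R(U)$ equal $1$ at $\top$, and $0$ at $\bot$ and at open states. At a contested state, let
$$R(U)(B,h,q,p,T)=\frac1{w(B)}\max_C\Big(|C|+\sum_{B'}w(B')\,U(B',h,q)\Big).$$
Here $C$ ranges over the nonempty chains in $T$, and $B'$ over the parts of positive width obtained by cutting along $C$.

Every such part has both endpoints among the test points and the endpoints of $B$. By Fact 2.1, $R$ is a reward rule of arity $m=(K+2)^2$. The maximum is a longest-path computation, which takes time $O(K^2)$.

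**Claim 5.1.** *Let $s$ be an open or contested state with block $B$. Then $w(B)V_j(s)$ is the optimal expected score from $s$ when $j$ griddings remain.*

*Proof.* For $j=0$ the block is discarded, and both quantities are zero. For $j\ge1$ we use induction on $j$ and then on the width, treating contested states before open states of the same width.

At a contested state, cutting at the pivot and then playing optimally yields
$$1+\sum_{B'}w(B')V_j(B',h,q)=w(B)\,PV_j(s).$$
The best gridding yields $w(B)R(V_{j-1})(s)$. The larger of the two is $w(B)V_j(s)$.

At an open state the reward is zero, so $V_j=PV_j$. Condition on the first round. If the block is discarded, both the score and the conditional value are zero. If the round is contested, the previous paragraph applies. If it is uncontested, the cut is forced, and the score is $1+\sum_{B'}w(B')V_j(B',h,q')$ with the updated counter $q'$. Since $V_j=PV_j$ at the open states of the parts, this is again $w(B)$ times the conditional value. ∎

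**Algorithm.** Use Theorem 4.1 to estimate $V_L(\text{root},H,Q)$ within $3\eta$, and output $n$ times the estimate.

**Correctness.** By Claim 5.1, $nV_L(\text{root},H,Q)=\mathrm{val}$. By Proposition 3.1, the output is within $7\eta n\le\varepsilon n$ of $\mathrm{ht}$ with probability at least $3/4$.

**Query complexity.** We have $W=O(Q+K^2)=\mathrm{poly}(1/\varepsilon)\log n$, while $Dm=\mathrm{poly}(1/\varepsilon)$ and $L=O(\log^2(1/\varepsilon))$. The total cost is
$$W\cdot(Dm)^{O(L+\log(1/\eta))}=2^{O(\log^3(1/\varepsilon))}\log n .$$
This proves Theorem 1.3. For an array, each comparison takes two queries to $f$, so Theorem 1.1 follows. ∎

## 6 Tolerant testing and applications

We use the following known lower bound.

**Theorem 6.1** ([EKKRV00, Fis04]). *There is a constant $\varepsilon_0>0$ such that distinguishing monotone arrays $f\colon[n]\to\mathbb R$ from those $\varepsilon_0$-far from monotone requires $\Omega(\log n)$ queries, even adaptively and with two-sided error.*

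*Proof of Corollary 1.2.* The distance from $f$ to monotonicity is $1-\mathrm{lis}(f)/n$. Estimate it within $(\varepsilon_2-\varepsilon_1)/3$ by Theorem 1.1, and compare the result with $(\varepsilon_1+\varepsilon_2)/2$. Conversely, any such tolerant tester solves the problem in Theorem 6.1. ∎

*Proof of Corollary 1.4.* For an interval $I$, let $\ell(I)$ be the length of the longest non-decreasing or non-increasing subsequence of $f$ within $I$. The distance in question is $1-\frac1n\max\sum_I\ell(I)$, where the maximum is over partitions of $[n]$ into at most $k$ intervals.

Here one gridding, as in [CGGKW16], is enough. Divide $[n]$ into at most $g=\lceil4k/\varepsilon\rceil$ consecutive cells of length at most $\lceil n/g\rceil$. Moving each breakpoint left to a cell boundary decreases the sum by at most $kn/g\le\varepsilon n/4$.

For each of the $O(g^2)$ unions $I$ of consecutive cells, estimate $\ell(I)$ within $\varepsilon|I|/2$ by applying Theorem 1.1 to $f$ and $-f$. Taking medians of $O(\log g)$ runs makes all these estimates correct with probability at least $3/4$. Maximizing over partitions that respect the cells then gives the distance within $\varepsilon$. ∎
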